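\documentclass[11pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{theorem}{Theorem}
\newtheorem{prop}{Proposition}

\def\id{{\rm id}}
\def\Hom{{\rm Hom}}
\def\tr{{\rm tr}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\fG{\mathfrak{G}}
\def\fU{\mathfrak{U}}
\def\cB{{\cal B}}
\def\cC{{\cal C}}
\def\cD{{\cal D}}
\def\cF{{\cal F}}
\def\cW{{\cal W}}
\def\G{\mathsf{G}}
\def\hR{\hat R}

\title{\bf\sf Universal Solutions of the Shifted Cocycle Equation\\
on Homogeneous Height Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $\fG$ semisimple and $q$ not a root of unity, we find all solutions of the
shifted cocycle equation for $\fU_q(\fG)$ which have subexponential growth and
whose height graph is finite or, more generally, quasi-transitive. No weight
condition is assumed. The heights necessarily form a quotient of the weight
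lattice, and the solution obeys the linear equation of Arnaudon, Buffenoir,
Ragoucy and Roche, modified by a generalized Belavin--Drinfeld triple. In
particular we classify, in every Dynkin type, the finite semisimple module
categories of subexponential growth.
\end{abstract}

\section{Introduction}

Let $\fG$ be a complex semisimple Lie algebra with weight lattice $P$, let $P_0$
be a subgroup of $P$, and put $\Lambda=P/P_0$. The shifted cocycle equation is
\begin{equation}\label{cocycle}
(\Delta\otimes\id)(J(\lambda))\,J_{12}(\lambda+h^{(3)})
=(\id\otimes\Delta)(J(\lambda))\,J_{23}(\lambda),\qquad\lambda\in\Lambda .
\end{equation}
Here $J(\lambda)$ is an invertible operator on $V\otimes W$, natural in the
finite dimensional $\fU_q(\fG)$-modules $V$ and $W$, which preserves weights
modulo $P_0$, and $h^{(3)}$ is the weight of the third factor. For each solution,
$J_{21}(\lambda)^{-1}RJ(\lambda)$ solves the quantum dynamical Yang--Baxter
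equation of Gervais, Neveu and Felder \cite{GN,Fe}. A meromorphic solution in a
continuous variable gives a solution of (\ref{cocycle}) on every orbit of the
shifts along which it is regular and invertible.

Babelon \cite{Ba} solved (\ref{cocycle}) for $sl(2)$. Arnaudon, Buffenoir, Ragoucy
and Roche \cite{ABRR} solved it for every simple $\fG$, with $P_0=0$, by means of
a linear equation and an infinite product; see also \cite{Fr,JKOS}. Their solution
is the fusion operator of Verma modules \cite{EV}. Etingof, Schedler and
Schiffmann \cite{ESS} inserted a generalized Belavin--Drinfeld triple in the
linear equation, and thereby quantized the classical solutions listed in
\cite{BD,Sc}. These constructions leave open whether other solutions exist at a
fixed value of $q$.

The form of (\ref{cocycle}) already assumes that the heights $\lambda$ make up a
group and that the steps between them are weights. In a face model, however, the
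heights may be the vertices of a general graph, such as the McKay graph of a finite
subgroup. We shall therefore treat the following more general problem. For a set
$\Omega$, let $\cB(\Omega)$ be the category of graded vector spaces
$X=\bigoplus_{\lambda',\lambda\in\Omega}X_{\lambda'\lambda}$ with finite
dimensional rows and columns, and with tensor product
$(X\otimes Y)_{\lambda''\lambda}=\bigoplus_{\lambda'}
X_{\lambda''\lambda'}\otimes Y_{\lambda'\lambda}$. Let $\cC$ be the category of
finite dimensional $P$-graded $\fU_q(\fG)$-modules. A {\em twist on $\Omega$} is a
linear tensor functor $\cF:\cC\to\cB(\Omega)$. This is the same as a semisimple
$\cC$-module category with simple objects indexed by $\Omega$. Isomorphisms of
twists are allowed to relabel the heights.

We view a basis of $\cF(V)_{\lambda'\lambda}$ as the set of {\em edges of $V$}
from $\lambda$ to $\lambda'$, and call its dimension a multiplicity. We say that
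$\cF$
\begin{itemize}
\item is {\em connected} if any two heights are joined by an edge of some $V$;
\item is {\em homogeneous} if the group of permutations of $\Omega$ preserving
all multiplicities has finitely many orbits, as is the case when $\Omega$ is
finite;
\item has {\em subexponential growth} if the number of edges of the simple module
$V_\mu$ leaving a given height is $e^{o(|\mu|)}$.
\end{itemize}
A solution of (\ref{cocycle}) is the tensor structure of a twist on $\Lambda$,
with $\cF(V)_{\lambda+m,\lambda}=\bigoplus_{\nu\in m}V[\nu]$. It has all three
properties. Our main result is the following.

\begin{theorem}
Assume that $q$ is not a root of unity. Every non-resonant datum $(P_0,b,t)$, in
the sense of section~\ref{sec:sol}, defines a solution of (\ref{cocycle}) on
$P/P_0$. Conversely, every connected homogeneous twist of subexponential growth is
isomorphic to one of these solutions.
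\end{theorem}

Thus both the weight condition and the linear equation are consequences of the
cocycle identity. For finite $\Omega$ the theorem becomes an explicit bijection
(proposition~\ref{finite}). It shows, for instance, that the McKay graph of a
non-abelian finite subgroup never carries a twist.

The classifications at fixed $q$ known to us concern type $A$ or assume unitarity.
Etingof and Ostrik \cite{EO} treat $sl(2)$. Ohn \cite{Oh} treats $sl(3)$ with one
height and classical dimensions. Hoshino \cite{Ho} treats $sl(n)$ when the
multiplicities are prescribed to be those of a Levi subgroup; our theorem overlaps
with that work when the subgroup is the maximal torus. Neshveyev and Yamashita
\cite{NY} classify unitary twists with one height and classical dimensions.

Neither homogeneity nor the growth condition can be dropped. The regular module
category $\cC$ has polynomial growth and is not on our list. For $sl(2)$ there are
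twists with one height in which the vector representation has any dimension
$n>2$ \cite{EO}.

Section~\ref{sec:sol} constructs the solutions, which for generic parameters and
torsion free $\Lambda$ are essentially those of \cite{ESS}. We describe them as
inverse Shapovalov forms, in the spirit of \cite{EV,Ho}, because this gives their
exact range of existence. Section~\ref{sec:lines} produces highest weight lines in
an abstract twist, and section~\ref{sec:class} completes the classification. There
we use expectation values of intertwiners, as in \cite{EV,NT}, and the square of
the antipode, which is also a basic invariant in \cite{Oh}.

\section{Notations}

We fix $q\in\C^\times$, not a root of unity, and a logarithm of $q$. We write
$\alpha_i$ and $\varpi_i$, $i\in I$, for the simple roots and fundamental weights,
$Q^+$ and $P^+$ for the monoids they generate, $\rho$ for the Weyl vector and
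$\cW$ for the Weyl group. Short roots have square length $2$. The {\em degree} of
a weight $\beta$ is $(\rho,\beta)$. The module $V_\mu$ has highest vector $v_\mu$,
dual covector $v_\mu^*$ and extremal vectors $v_{w\mu}$. Its dual $\bar V_\mu$ has
lowest vector $\bar v_\mu$, of weight $-\mu$, and dual covector $\bar v_\mu^*$.

Let $b$ be a bicharacter of $P$ with $b(\nu,\nu)=q^{(\nu,\nu)}$. It can be written
$b(\nu,\nu')=q^{(\nu,\nu')}\omega(\nu,\nu')/\omega(\nu',\nu)$ for a bicharacter
$\omega$. Twisting the coproduct by $\omega$ gives another presentation of the same
braided category $\cC$. A solution $J$ of (\ref{cocycle}) in that presentation is
the solution $\omega J$ in the usual one. Let $g_\kappa$ and $g'_\kappa$ act on
vectors of weight $\nu$ by $b(\kappa,\nu)$ and $b(\nu,\kappa)$, and put
$K_i=g'_{\alpha_i}$, $K_i'=g_{\alpha_i}^{-1}$. After multiplying the Chevalley
generators by invertible functions of the weight, we have
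\[
[e_i,f_k]=\delta_{ik}(K_i-K_i'),\qquad
\Delta e_i=e_i\otimes K_i+1\otimes e_i,\qquad
\Delta f_i=f_i\otimes1+K_i'\otimes f_i .
\]
The $e_i$ generate $U^+$ and the $f_i$ generate $U^-$. The $R$-matrix is $R=b\hR$
with $\hR=1+\sum_ie_i\otimes f_i+\cdots\in\prod_\beta U^+_\beta\otimes
U^-_{-\beta}$. It satisfies $R\Delta=\Delta^{\rm op}R$ and
$(\id\otimes\Delta)R=R_{13}R_{12}$, and the braiding is $c={\rm flip}\circ R$.
Let $\partial_k$ and $\partial_k'$ be the derivations on $U^+$ sending $e_i$ to
$\delta_{ik}K_k$ and $\delta_{ik}K_k'$ respectively. Then
\begin{equation}\label{der}
[u,f_k]=\partial_ku-\partial_k'u,\qquad
\Delta u=1\otimes u+\sum_ie_i\otimes\partial_iu+\cdots\qquad(u\in U^+).
\end{equation}

We use two standard facts \cite{Ja,Lu}, and their mirror images for lowest
weights. They hold when $\kappa$ is sufficiently dominant.
\begin{itemize}
\item[(A)] The map $\varphi\mapsto(1\otimes v_\kappa^*)\varphi(v_{\kappa+\nu})$,
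called the expectation value, is a bijection
$\Hom(V_{\kappa+\nu},V\otimes V_\kappa)\to V[\nu]$. The map
$\psi\mapsto v^*_{\kappa+\nu}\psi(v_\kappa\otimes\cdot)$ is a bijection
$\Hom(V_\kappa\otimes V,V_{\kappa+\nu})\to V[\nu]^*$.
\item[(B)] The map $u\mapsto v_\kappa^*u$ is a bijection
$U^+_\beta\to V_\kappa[\kappa-\beta]^*$.
\end{itemize}

\begin{prop}\label{natural}
Let $u$ be a natural endomorphism of the underlying space of modules. If
$u(v_\mu\otimes x)=v_\mu\otimes ux$ for all $\mu$ and $x$, then
$u\in\prod_\beta U^+_\beta$. If $u(x\otimes\bar v_\mu)=ux\otimes\bar v_\mu$ for
all $\mu$ and $x$, then $u\in\prod_\beta U^-_{-\beta}$.
\end{prop}

\begin{proof}
We prove the first statement; the second is its mirror image. Both $u$ and $U^+$
commute with the maps $\psi(v_\kappa\otimes\cdot)$ of (A). By (B), for large
$\kappa$ there is a unique $u_{\beta,\kappa}\in U^+_\beta$ with
$v_\kappa^*u=v_\kappa^*u_{\beta,\kappa}$ on $V_\kappa[\kappa-\beta]$. Represent
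$\xi\in V[\nu]^*$ as in (A), and let $x\in V[\nu-\beta]$. Then $\xi(ux)=0$ if
$\beta\notin Q^+$, and otherwise $\xi(ux)=\xi(u_{\beta,\kappa+\nu}x)$ for all
large $\kappa$. As $U^+_\beta$ acts faithfully on some $V$, the element
$u_{\beta,\kappa}$ is eventually independent of $\kappa$.
\end{proof}

The category $\cB(\Omega)$ has duals
$(X^*)_{\lambda\lambda'}=(X_{\lambda'\lambda})^*$ and an obvious pivotal
structure. Comparing it with the pivotal structure $q^{2\rho}$ of $\cC$, we get a
canonical tensor automorphism $\G$ of any twist $\cF$. It commutes with all tensor
automorphisms, and $\cF$ carries right quantum traces to ordinary traces weighted
by $\G$. In particular
\begin{equation}\label{traces}
\sum_\lambda\tr\big(\G\,|\,\cF(V)_{\lambda'\lambda}\big)=\dim_qV,\qquad
\tr_2\big((1\otimes\G)\,\cF(c^{-1}_{V_\mu,V_\mu})\big)=q^{-(\mu,\mu+2\rho)} .
\end{equation}

\section{Universal solutions attached to Belavin--Drinfeld data}\label{sec:sol}

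Fix $P_0$ and $b$. Consider families $J_m=\sum J_m^{\beta,\gamma}$,
$m\in\Lambda$, where $J_m^{\beta,\gamma}\in U^+_\beta\otimes U^-_{-\gamma}$
vanishes unless $\beta-\gamma\in P_0$. Such a family acts by
$J(\lambda)(x\otimes y)=J_{\lambda+\nu}(x\otimes y)$ when $y$ has weight $\nu$.
Equation (\ref{cocycle}) then says that
\begin{equation}\label{middle}
(\Delta\otimes\id)(J_m)\,(J_{m+\nu})_{12}=(\id\otimes\Delta)(J_{m+\nu})\,(J_m)_{23}
\end{equation}
on vectors whose middle factor has weight $\nu$. We call a solution
{\em triangular} if $J^{0,0}_m=1$ and all other $J^{\beta,0}_m$, $J_m^{0,\gamma}$
vanish. We call it {\em graded} if $J^{\beta,\gamma}_m=0$ whenever $\beta$ and
$\gamma$ have different degrees. We define $\iota_i(m)\in\prod_\gamma
U^-_{-\gamma}$ by $\sum_\gamma J_m^{\alpha_i,\gamma}=e_i\otimes\iota_i(m)$.

A {\em datum} consists of $P_0$, $b$ and a matrix function
$t=(t_{ki})_{k,i\in I}$ on $\Lambda$ such that
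\begin{equation}\label{datum}
t_{ki}(m)=b(\kappa,\alpha_i)\,b(\alpha_k,\kappa)\,t_{ki}(m+\kappa)\quad(\kappa\in P),
\qquad t_{ki}=0\ \mbox{ unless }\ \alpha_i-\alpha_k\in P_0 .
\end{equation}

\begin{prop}\label{triple}
The pairs $(i,k)$ with $t_{ki}\neq0$ form the graph of a generalized
Belavin--Drinfeld triple $T$, that is, of an isometric bijection between two sets
of simple roots.
\end{prop}

\begin{proof}
Let $t_{ki}$ and $t_{k'i'}$ be nonzero. Apply (\ref{datum}) to $t_{ki}$ with
$\kappa=\alpha_{i'}-\alpha_{k'}$, and to $t_{k'i'}$ with
$\kappa=\alpha_i-\alpha_k$. The product of the two identities is
$q^{2(\alpha_i,\alpha_{i'})-2(\alpha_k,\alpha_{k'})}=1$. So scalar products are
preserved, and in particular $i=i'$ if and only if $k=k'$.
\end{proof}

By (\ref{datum}), for $u\in U^+$ the operator
$K_k'^{-1}(\partial_k'u-\sum_it_{ki}(m+\nu)\partial_iu)$ acts on vectors of weight
$\nu$ as an element $D_k^mu\in U^+$ which does not depend on $\nu$. Explicitly,
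$D_k^m1=0$ and
\begin{equation}\label{D}
D_k^m(e_iu)=b(\alpha_k,\alpha_i)\,e_iD^m_ku+\big(1-t(m-\beta)\big)_{ki}\,u
\qquad(u\in U^+_\beta).
\end{equation}
The operator $D^m_k$ lowers the degree by that of $\alpha_k$, and the weight
modulo $P_0$ by $\alpha_k$. We call the datum {\em non-resonant} if, for every
$m$, the common kernel of the $D_k^m$ is $\C1$.

In a given degree and for a given $m$, resonance is an algebraic condition on
$t(0)$. It fails at $t=0$, where the $D_k^m$ are the usual skew derivations
\cite[1.2.15]{Lu}. Conjugation by $s\in\Hom(P,\C^\times)$ multiplies $t_{ki}$ by
$s(\alpha_k-\alpha_i)$ and does not affect resonance. If $T$ has no cycle, such a
conjugation brings $t(0)$ arbitrarily close to $0$, so the datum is automatically
non-resonant.

\begin{prop}\label{exist}
For a non-resonant datum there is a unique family
$J_m=1+(\mbox{terms with }\beta\neq0)$ such that
\begin{equation}\label{rec}
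(D_k^m\otimes1)J_m=-(1\otimes f_k)J_m\qquad(k\in I).
\end{equation}
It is a graded triangular solution of (\ref{cocycle}).
\end{prop}

\begin{proof}
Uniqueness follows from non-resonance by induction on the degree.

For a word $f=f_{k_1}\cdots f_{k_n}$ of weight $-\gamma$, put
$D_f=D^m_{k_n}\cdots D^m_{k_1}$. Let $f^{(p)}$ be $f$ with its $p$-th letter
removed, let $\gamma_p=\alpha_{k_1}+\cdots+\alpha_{k_{p-1}}$, and set
\[
d_if=\sum_{p:\,k_p=i}b(\gamma_p,\alpha_i)f^{(p)},\qquad
d_i'f=\sum_{p:\,k_p=i}b(\alpha_i,\gamma_p)^{-1}f^{(p)} .
\]
Since $[e_i,f]=K_id_if-K_i'd_i'f$, the maps $d_i$ and $d_i'$ preserve the ideal of
relations of $U^-$. For $u\in U^+_\beta$, equations (\ref{datum}) and (\ref{D})
give
\[
D_f(e_iu)=b(\gamma,\alpha_i)\,e_iD_fu+D_{d_if}u-\sum_kt_{ki}(m-\beta)D_{d_k'f}u .
\]
By induction on the degree of $u$, we get $D_f=0$ for $f$ in that ideal. Hence
$S(f)=(-1)^n\varepsilon\circ D_f$, where $\varepsilon$ is the counit, defines a map
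from $U^-$ to the graded dual of $U^+$. It is onto by non-resonance, hence
bijective in each degree. Define $J_m$ by $(S(f)\otimes1)J_m=f$ for all $f$. This
family is graded and triangular, and it satisfies (\ref{rec}) because
$S(f)\circ D_k^m=-S(f_kf)$.

It remains to prove (\ref{middle}). Apply both sides to
$1\otimes y\otimes z\in U^+\otimes Y\otimes Z$, where $y$ has weight $\nu$. Both
results have the component $1\otimes J_m(y\otimes z)$ in degree zero. The right
hand side is a solution $\Xi$ of
\begin{equation}\label{rec3}
(D_k^{m+\nu}\otimes1\otimes1)\,\Xi=-(1\otimes\Delta f_k)\,\Xi .
\end{equation}
By non-resonance it suffices to show that the left hand side is one too. On
$U^+\otimes Y$ put $\cD_k=(1\otimes K_k'^{-1})(D_k^{m+\nu}\otimes1+1\otimes f_k)$.
Equations (\ref{datum}), (\ref{D}) and the relation for $[e_i,f_k]$ give
\[
\cD_k\Delta(e_i)-b(\alpha_k,\alpha_i)\Delta(e_i)\cD_k=\big(1-t(m+\nu-\nu')\big)_{ki}
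\]
on vectors of total weight $\nu'$. The vector $\zeta=J_{m+\nu}(1\otimes y)$ has
weight $\nu$ modulo $P_0$, and $\cD_k\zeta=0$ by (\ref{rec}). Comparing with
(\ref{D}), we find $\cD_k\Delta(u)\zeta=\Delta(D_k^mu)\zeta$ for all $u\in U^+$.
Therefore $\Xi=(\Delta\otimes\id)(J_m)(\zeta\otimes z)$ satisfies
$(\cD_k\otimes1)\Xi=-(1\otimes1\otimes f_k)\Xi$, which is (\ref{rec3}).
\end{proof}

The next proposition characterizes these solutions and gives their linear
equation.

\begin{prop}\label{linear}
A graded triangular solution $J$ comes from a non-resonant datum if and only if,
for every $m$, the $\iota_i(m)$ are linearly independent. In that case
\begin{equation}\label{lineq}
\hR\,J_m=(\tau_m\otimes1)J_m ,
\end{equation}
where $\tau_m:U^+\to U^+$ is determined by $\tau_m(1)=1$,
$\tau_m(e_i)=\sum_kt_{ki}(m)e_k$ and
\begin{equation}\label{tau}
\tau_m(uu')=\tau_{m-\beta}(u)\,\tau_m(u')\qquad(u'\in U^+_\beta).
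\end{equation}
\end{prop}

\begin{proof}
Applying $\varepsilon\otimes1$ to (\ref{rec}) gives
\begin{equation}\label{iota}
\sum_i\big(1-t(m)\big)_{ki}\,\iota_i(m)=-f_k ,
\end{equation}
so the condition is necessary, and $J$ determines $t$. Assume now that the
condition holds.

For $\phi$ in the graded dual of $U^-$, put $B_m(\phi)=(1\otimes\phi)J_m$ and
$B_m'(\phi)=(1\otimes\phi)(\hR J_m)$. Both maps preserve the degree and the weight
modulo $P_0$. By (B), a functional on $U^-_{-\gamma}$ has the form
$\phi_y(u)=\bar v_\kappa^*(uy)$ with $y\in\bar V_\kappa[\gamma-\kappa]$, for any
large $\kappa$. Let $z\in\bar V_{\kappa'}$, put $m'=m+\gamma-\kappa$, and let
$\phi(u)=(\bar v_\kappa^*\otimes\bar v^*_{\kappa'})\Delta(u)J_m(y\otimes z)$.
Apply (\ref{middle}) to $1\otimes y\otimes z$ and pair with
$\bar v_\kappa^*\otimes\bar v_{\kappa'}^*$. Then do the same after multiplying
(\ref{middle}) on the left by $R_{13}R_{12}$. Since $\bar v_\kappa^*e_i=0$, the
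results are
\begin{equation}\label{mult}
B_{m'}(\phi)=g_\kappa^{-1}B_m(\phi_z)g_\kappa\cdot B_{m'}(\phi_y),\qquad
B'_{m'}(\phi)=g'_\kappa B'_m(\phi_z)g_\kappa'^{-1}\cdot B'_{m'}(\phi_y).
\end{equation}
By hypothesis, the image of $B_m$ contains each $e_i$ modulo products of
generators. The first identity and induction on the degree show that every $B_m$
is onto, hence bijective.

Put $\tau_m=B_m'B_m^{-1}$, so that (\ref{lineq}) holds. For $y=\bar v_\kappa$,
(\ref{mult}) gives
$\tau_{m-\kappa}(g_\kappa^{-1}ug_\kappa)=g_\kappa'\tau_m(u)g_\kappa'^{-1}$ for all
dominant $\kappa$, hence for all $\kappa\in P$. For general $y$ it then gives
(\ref{tau}). Let $t_{ki}(m)$ be the coefficient of $e_k$ in $\tau_m(e_i)$. The
identity just obtained shows that $t$ satisfies (\ref{datum}). By (\ref{tau}),
$\tau_m$ preserves the span of the products of at least two generators, so the
coefficient of $e_k$ in (\ref{lineq}) is (\ref{iota}).

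The coefficient of $e_i$ in the first factor of (\ref{middle}) is
\[
(\partial_i\otimes1)J_m+J_m\big(\iota_i(m+\nu)\otimes1\big)
=\Delta\big(\iota_i(m+\nu)\big)J_m .
\]
Multiply by $(1-t(m+\nu))_{ki}$, sum over $i$, and use (\ref{iota}) and
(\ref{der}). We obtain
\[
\Big(\big(\partial_k'-\textstyle\sum_it_{ki}(m+\nu)\partial_i\big)\otimes1\Big)J_m
=-(K_k'\otimes f_k)J_m
\]
on vectors whose first factor has weight $\nu$. This is (\ref{rec}). By iteration,
$(S(f)\otimes1)J_m=f$ for all words $f$. As $B_m$ is bijective, the functionals
$S(f)$ span the graded dual of $U^+$, so the datum is non-resonant.

Finally let $u_k$ be the coefficient of $f_k$ in $J_m$. By (\ref{rec}),
$D^m_lu_k=-\delta_{lk}$. The element $-\sum_i(1-t(m))^{-1}_{ik}e_i$ satisfies the
same equations, so it equals $u_k$, and the $u_k$ span $\bigoplus_i\C e_i$. Since
$\tau_m(u_k)=u_k+e_k$, the map $\tau_m$ preserves this span, which gives the
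formula for $\tau_m(e_i)$.
\end{proof}

By (\ref{tau}), the map $\tau:(X_m)\mapsto((\tau_m\otimes1)X_m)$ is multiplicative
on the operators $X(\lambda)$. Iterating (\ref{lineq}) gives
\[
J=\hR^{-1}\,\tau(\hR^{-1})\,\tau^2(\hR^{-1})\cdots .
\]
On given modules and at a given height, this product is finite if $T$ has no
cycle, and converges if $t(0)$ is small. For $P_0=0$, $b=q^{(\cdot,\cdot)}$ and
$t_{ii}(m)=q^{(\alpha_i,\alpha_i+\mu-2m)}$, it is the product of \cite{ABRR}, and
(\ref{lineq}) is the linear equation of that paper.

\medskip
{\it Example: case of $sl(2)$}
\medskip

Put $[n]=1+q^2+\cdots+q^{2n-2}$. Equation (\ref{D}) gives
$D^me^n=[n](1-q^{2n-2}t(m))\,e^{n-1}$, whence Babelon's formula
\[
J_m=\sum_{n\geq0}\frac{(-1)^n\,e^n\otimes f^n}{[n]!\,\prod_{j=0}^{n-1}(1-q^{2j}t(m))}.
\]
If $P_0\neq0$ then $t=0$. If $P_0=0$, the datum is non-resonant exactly when
$t(0)\notin q^{2\Z}$.

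\section{Highest weight lines in a homogeneous twist}\label{sec:lines}

A {\em line system} in a twist $\cF$ consists of an identification of a subset of
$\Omega$ with a quotient $\Lambda$ of $P$, and of idempotents $\Pi_\mu$ of
$\cF(V_\mu)$, $\mu\in P^+$, with two properties.
\begin{itemize}
\item The image of $\Pi_\mu$ is the sum of one line in
$\cF(V_\mu)_{\lambda+\mu,\lambda}$ for each $\lambda\in\Lambda$.
\item $\Pi_\mu\otimes\Pi_\nu$ is $\Pi_{\mu+\nu}$ on the summand $V_{\mu+\nu}$ of
$V_\mu\otimes V_\nu$, and is zero on the other summands.
\end{itemize}
We shall find one by descending through Levi subalgebras. In this section
$b=q^{(\cdot,\cdot)}$.

For $S\subset I$, let $\cC_S$ be the category of finite dimensional $P$-graded
modules over the $e_i,f_i$ with $i\in S$. Its simple objects $V^S_\mu$ are indexed
by the $S$-dominant weights. Our definitions concerning twists, and the identities
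(\ref{traces}) with $\rho$ replaced by the Weyl vector of $S$, apply to $\cC_S$. A
{\em grading} of a twist is a natural $\mathbb R$-grading of the $\cF(V)$ which is
additive under tensor products. We choose the edges homogeneous and write $\deg$
for their degree. To {\em shift} a grading by a function $a$ on $\Omega$ is to add
$a(\lambda')-a(\lambda)$ to the degree of every edge from $\lambda$ to $\lambda'$.

\begin{prop}\label{PF}
Let $\cF$ be a connected twist of $\cC_S$ with a grading, and let $\Gamma$ act on
$\Omega$ with finitely many orbits, preserving the graded multiplicities. For each
real $s$ there are a positive $\Gamma$-invariant function $u_s$, an $S$-dominant
real weight $y_s$ and numbers $d_s(\mu)$ such that
\begin{equation}\label{eigen}
\sum_{\epsilon:\lambda\to\lambda'}e^{s\deg\epsilon}\,u_s(\lambda')=d_s(\mu)\,u_s(\lambda),
\qquad e^{(y_s,\mu)}\leq d_s(\mu)\leq e^{(y_s,\mu)}\dim V^S_\mu ,
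\end{equation}
the sum being over the edges of $V_\mu^S$ leaving $\lambda$. If $\cF$ has
subexponential growth, then $y_0=0$. In that case at most $C\dim V$ edges of $V$
leave or enter any height, for some constant $C$.
\end{prop}

\begin{proof}
The sums in (\ref{eigen}) define a representation of the character ring of $\cC_S$
on the $\Gamma$-invariant functions, by commuting nonnegative matrices. Some finite
sum of these is irreducible, so they share a Perron--Frobenius eigenvector $u_s$.
The eigenvalue $d_s$ is a ring homomorphism which is positive on modules. It is
the evaluation of characters at some $\theta\in\Hom(P,\C^\times)$, and we can
choose $\theta$ so that $y_s=\log|\theta|$ is $S$-dominant. The upper bound
follows.

For $V=V_\mu^S$, the $n$-th Adams operation applied to the character of $V$ is the
alternating sum of the $n$ hook Schur functors of $V$. Each of them is a summand of
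$V^{\otimes n}$. Hence $|\sum_\nu\dim V[\nu]\,\theta(\nu)^n|\leq n\,d_s(\mu)^n$ for
all $n$, which gives the lower bound.

If the growth is subexponential, the lower bound for $n\mu$, $n\to\infty$, gives
$(y_0,\mu)\leq0$ for all $S$-dominant $\mu$. So $y_0=0$, and the bound on outgoing
edges follows. Incoming edges of $V$ are outgoing edges of $V^*$.
\end{proof}

We also need Trofimov's theorem \cite{Tr}: if a connected, locally finite, vertex
transitive graph has polynomial growth, then its vertices can be partitioned
invariantly into finite blocks so that the automorphism group acts on the blocks
through a finitely generated virtually nilpotent group, with finite stabilizers.

Suppose now that $\Gamma_0$ acts with finitely many orbits on an infinite,
connected, locally finite graph of polynomial growth. Apply the theorem to one
orbit, two of its points being joined when their distance is at most a suitable
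constant. An infinite finitely generated virtually nilpotent group has a subgroup
of finite index which maps onto $\Z$. So there are a subgroup $\Gamma_1$ of finite
index in $\Gamma_0$ and a nonzero homomorphism $\xi:\Gamma_1\to\Z$ which vanishes
on the stabilizer of a vertex.

\begin{prop}\label{lines}
A connected homogeneous twist of $\cC$ of subexponential growth has a line system
which commutes with all its tensor automorphisms.
\end{prop}

\begin{proof}
Let $\cF$ be a connected homogeneous twist of $\cC_S$ of subexponential growth,
with $S\neq\emptyset$. We shall extract from it a twist of the same kind for a
proper subset of $S$. Let $Q_S$ be the lattice generated by the $\alpha_i$,
$i\in S$. Call a module {\em adjoint} if its weights lie in $Q_S$.

\smallskip
{\it Step 1: a grading.} We construct a grading, and a group $\Gamma$ as in
proposition~\ref{PF}, such that
\begin{itemize}
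\item[$(*)$] no $\Gamma$-invariant shift gives degree zero to all edges of adjoint
modules.
\end{itemize}
Call {\em cells} the classes of heights joined by edges of adjoint modules. The
group $P/Q_S$ acts transitively on the cells. The one dimensional modules of
$\cC_S$ form a subgroup of finite index in $P/Q_S$. They permute $\Omega$, and
they preserve multiplicities because they commute with all modules. Choose a
lattice $Z$ of such modules which acts freely on the set of cells, with finitely
many orbits.

Suppose that the cells are finite. Since $q$ is not a root of unity, Kronecker's
theorem gives an absolute value on $\C$, possibly non-archimedean, with
$|q|\neq1$. Grade $\cF$ by the logarithms of the absolute values of the eigenvalues
of $\G$. As $Z$ acts freely, a shift gives degree zero to all edges of modules in
$Z$. Then $\Gamma=Z$ preserves the graded multiplicities. If $(*)$ failed, the
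eigenvalues of $\G$ on a given cell would be bounded uniformly over all adjoint
$V$. By (\ref{traces}) and proposition~\ref{PF}, we would get
$|\dim_qV|\leq C'\dim V$ for these modules. This is false, because the quantum
dimensions grow exponentially.

Suppose that the cells are infinite. The edges of a self-dual generator of the
adjoint modules make each cell a connected, locally finite graph. It has polynomial
growth by proposition~\ref{PF}. Let $\Gamma_0$ be the group of permutations which
preserve the multiplicities and one cell. It preserves every cell, has finitely
many orbits on each, and commutes with $Z$. Take $\Gamma_1$ and $\xi$ as above. The
stabilizers of any two heights are commensurable, by local finiteness, so $\xi$
vanishes on all of them. Put $\Gamma=\Gamma_1\times Z$. There is a function $a$ on
$\Omega$ with $a(\gamma\zeta\lambda)=a(\lambda)+\xi(\gamma)$ for
$\gamma\in\Gamma_1$ and $\zeta\in Z$. The shift of the zero grading by $a$
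satisfies $(*)$, since $\xi\neq0$.

\smallskip
{\it Step 2: the top degree.} Normalize $u_s$ by $\min u_s=1$. Applied to finitely
many generators of $\cC_S$, (\ref{eigen}) shows that $y_s/s$ and $(\log u_s)/s$
are bounded for $s\geq1$. Let them tend to $y$ and $a$ along a sequence
$s\to\infty$, and shift the grading by $a$. In the limit, (\ref{eigen}) says:
\begin{center}
for every $\lambda$, the largest degree of an edge of $V^S_\mu$ leaving $\lambda$
is $(y,\mu)$.
\end{center}
Put $S'=\{i\in S:(y,\alpha_i)=0\}$. If $S'=S$, the edges of adjoint modules have
degree $\leq0$, hence degree $0$ by duality. This contradicts $(*)$, so $S'\neq S$.

The weight spaces $V^S_\mu[\nu]$ with $(y,\nu)=(y,\mu)$ make up $V^{S'}_\mu$. The
constituents of $V^{S'}_\mu\otimes V^{S'}_{\mu'}$ arise in this way from the
constituents $V^S_\kappa$ of $V^S_\mu\otimes V^S_{\mu'}$ with
$(y,\kappa)=(y,\mu+\mu')$, and the other constituents have smaller $(y,\kappa)$.
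Let $\cF'(V^{S'}_\mu)$ be the part of degree $(y,\mu)$ of $\cF(V_\mu^S)$. It
follows that $\cF'$ is a tensor functor on the full subcategory
$\cC^+\subset\cC_{S'}$ of modules whose highest weights are $S$-dominant.

\smallskip
{\it Step 3: localization.} Let $\chi=\sum_{i\in S\setminus S'}\varpi_i$, viewed
as a one dimensional object of $\cC^+$. The edges of $\cF'$ define a directed graph
on the finite set $\Omega/\Gamma$. An edge of $\cF'(\chi)$ leaves every vertex, so
some strongly connected component contains a cycle of such edges. Let $\Omega'$ be
the preimage of this component. A path which leaves $\Omega'$ cannot return, so
the restriction of $\cF'$ to $\Omega'$ is still a tensor functor.

Its multiplicity matrices on $\Omega'/\Gamma$ commute, and some sum of them is
irreducible. They therefore share positive left and right eigenvectors. The
eigenvalue of the matrix of $\chi$ is at least $1$, because of the cycle. It is at
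most $1$, because $\cF'(\chi)^{\otimes n}\subset\cF(V^S_{n\chi})$ grows
polynomially. A nonnegative integer matrix with positive left and right
eigenvectors of eigenvalue $1$ is a permutation matrix. Hence $\cF'(\chi)$ is the
graph of an equivariant map $\Omega'\to\Omega'$ which permutes the
$\Gamma$-orbits. This map is onto. It is also injective, since otherwise its
iterates would have fibres of exponential size, against the bound on incoming
edges. So $\cF'(\chi)$ is invertible.

Every object of $\cC_{S'}$ is $N\otimes\chi^{-n}$ for some $N\in\cC^+$. The flip is
a natural isomorphism $\chi\otimes N\simeq N\otimes\chi$, equal to the identity for
$N=\chi$. Hence $N\otimes\chi^{-n}\mapsto\cF'(N)\otimes\cF'(\chi)^{-n}$ extends
$\cF'$ to a twist of $\cC_{S'}$. Restrict it to a connected component of $\Omega'$.
It is then connected and homogeneous, and it has polynomial growth.

\smallskip
{\it Step 4: conclusion.} Start from $S=I$ and repeat until $S=\emptyset$. A
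connected twist of $\cC_\emptyset$ consists of invertible objects indexed by $P$,
so its heights form a transitive $P$-set $\Lambda$. For $\mu\in P^+$, let $\Pi_\mu$
be the composite of the successive projections. Step 2 shows that this is a line
system. A tensor automorphism preserves the grading of step 1, and so induces an
automorphism of $\cF'$. By induction it commutes with the $\Pi_\mu$.
\end{proof}

\section{Classification of the universal solutions}\label{sec:class}

In this section $\cF$ is a connected homogeneous twist of $\cC$ of subexponential
growth.

\begin{prop}\label{gauge}
Given a line system in $\cF$, we have $\Omega=\Lambda$. Moreover there are a
bicharacter $b$ and natural isomorphisms
$\eta_\lambda:V\to\bigoplus_{\lambda'}\cF(V)_{\lambda'\lambda}$, sending $V[\nu]$
into $\cF(V)_{\lambda+\nu,\lambda}$ and $v_\mu$ into the image of $\Pi_\mu$, which
turn the tensor structure of $\cF$ into a triangular solution $J$.

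A tensor automorphism which commutes with the $\Pi_\mu$ acts on
$\eta_\lambda(V[\nu])$ by a scalar $k(\nu,\lambda)$, and
$k(\nu+\nu',\lambda)=k(\nu,\lambda+\nu')k(\nu',\lambda)$.
\end{prop}

\begin{proof}
Choose generators $\ell_\mu(\lambda)$ of the lines. Embed $V_{\mu+\nu}$ in
$V_\mu\otimes V_\nu$ by $v_{\mu+\nu}\mapsto v_\mu\otimes v_\nu$. The ratio of
$\ell_\mu(\lambda+\nu)\otimes\ell_\nu(\lambda)$ to $\ell_{\mu+\nu}(\lambda)$ is a
$2$-cocycle of $P^+$ with values in $M={\rm Map}(\Lambda,\C^\times)$. By the Koszul
resolution and Shapiro's lemma,
\[
H^2(P^+,M)=H^2(P,M)=H^2(P_0,\C^\times)=\Hom(\textstyle\bigwedge^2P_0,\C^\times),
\]
and every element of the last group extends to $\bigwedge^2P$. After rescaling the
$\ell_\mu(\lambda)$, the cocycle is thus a bicharacter $\omega$ of $P$. In the
corresponding presentation of $\cC$ we have
\begin{equation}\label{ell}
\ell_\mu\otimes\ell_\nu=\ell_{\mu+\nu},\qquad
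\ell_\mu^*\otimes\ell_\nu^*=\ell^*_{\mu+\nu},
\end{equation}
where $\ell_\mu^*$ is the dual covector vanishing on $\ker\Pi_\mu$, and heights are
omitted.

Represent $x\in V[\nu]$ by $\varphi$ and $\xi\in V[\nu']^*$ by $\psi$ as in (A),
using large weights $\kappa$ and $\kappa'$ respectively. Put
\[
\eta(x)=(1\otimes\ell_\kappa^*)\,\cF(\varphi)\,\ell_{\kappa+\nu},\qquad
\eta^*(\xi)=\ell^*_{\kappa'+\nu'}\,\cF(\psi)(\ell_{\kappa'}\otimes\cdot).
\]
We write $\eta_\lambda$ when the heights are chosen so that the result has source
$\lambda\in\Lambda$. By (\ref{ell}), the number $\langle\eta^*(\xi),\eta(x)\rangle$
is computed by the morphism
$V_{\kappa'+\kappa+\nu}\to V_{\kappa'+\kappa+\nu'}$ induced by
$(\psi\otimes1)(1\otimes\varphi)$. This morphism is zero for $\nu\neq\nu'$, and is
the scalar $\xi(x)$ for $\nu=\nu'$. Hence $\eta_\lambda$ is injective.

Take $u_0$ from proposition~\ref{PF}, and let $\lambda$ minimize it on $\Lambda$.
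Summing over the edges of $V=V_\mu$ leaving $\lambda$, we get
\[
\dim V\cdot u_0(\lambda)\ \geq\ \sum_{\epsilon:\lambda\to\lambda'}u_0(\lambda')
\ \geq\ \sum_\nu\dim V[\nu]\,u_0(\lambda+\nu)\ \geq\ \dim V\cdot u_0(\lambda).
\]
Equality holds throughout. So $u_0$ is constant on $\Lambda$, every $\eta_\lambda$
is bijective, and $\Omega=\Lambda$ by connectedness. As $\eta$ is the inverse
transpose of $\eta^*$, it does not depend on $\kappa$. It is clearly natural. An
automorphism commuting with the $\Pi_\mu$ multiplies $\ell_\mu(\lambda)$ by a
scalar $k(\mu,\lambda)$, which extends multiplicatively to $P$. The last assertion
then follows from the formula for $\eta$.

We have $\eta(v_\mu)=\ell_\mu$. The restriction of $1\otimes\varphi$ to
$V_{\mu+\kappa+\nu}\subset V_\mu\otimes V_{\kappa+\nu}$ has expectation value
$v_\mu\otimes x$, so $\eta(v_\mu\otimes x)=\eta(v_\mu)\otimes\eta(x)$. Next let
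$\varphi_0:V_\kappa\to\bar V_\mu\otimes V_\mu\otimes V_\kappa\to
\bar V_\mu\otimes V_{\mu+\kappa}$ be the coevaluation followed by the projection.
For a suitable normalization of $\bar v_\mu$, we have
\[
(1\otimes v^*_{\mu+\kappa})\varphi_0=\bar v_\mu\,v_\kappa^*,\qquad
(1\otimes\ell^*_{\mu+\kappa})\cF(\varphi_0)=\eta(\bar v_\mu)\,\ell_\kappa^* ,
\]
the second identity by (\ref{ell}). Using $(1\otimes\varphi_0)\varphi$, we get
$\eta(x\otimes\bar v_\mu)=\eta(x)\otimes\eta(\bar v_\mu)$.

Thus $J(\lambda)$ fixes all vectors $v_\mu\otimes x$ and $x\otimes\bar v_\mu$.
Equation (\ref{cocycle}) now gives
\begin{align*}
J(\lambda)\big((v_\mu\otimes x)\otimes y\big)&=v_\mu\otimes J(\lambda)(x\otimes y),\\
J(\lambda)\big(x\otimes(y\otimes\bar v_\mu)\big)&=J(\lambda-\mu)(x\otimes y)\otimes\bar v_\mu .
\end{align*}
Let $J_m$ act on $V\otimes W[\nu]$ as $J(m-\nu)$. Proposition~\ref{natural},
applied to each factor, gives $J_m\in\prod U^+_\beta\otimes U^-_{-\gamma}$. The
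family is triangular because it fixes $v_\mu\otimes x$ and $x\otimes\bar v_\mu$.
\end{proof}

Not every line system is suitable for proposition~\ref{linear}. The automorphism
$\G$ selects a good one.

\begin{prop}\label{chamber}
The line system can be chosen so that $J$ is graded and $\G$ acts on
$\eta_p(V[\nu])$, for $p\in P$, by $\Psi(p)/\Psi(p+\nu)$, where
\[
\Psi(p)=\sum_{w\in\cW}c_w\,q^{2(w\rho,p)},\qquad c_1\neq0 .
\]
\end{prop}

\begin{proof}
Start with the line system of proposition~\ref{lines}. Let $k$ be the function
attached to $\G$, and put $\Psi(p)=k(p,0)^{-1}$. Then
$k(\nu,p)=\Psi(p)/\Psi(p+\nu)$, and the first identity (\ref{traces}) reads
\[
\sum_\nu\dim V[\nu]\,\Psi(p-\nu)=\dim_qV\cdot\Psi(p).
\]
The point $q^{2\rho}$ of the torus has trivial stabilizer in $\cW$, so the
equations $\chi_V=\dim_qV$ on characters define its orbit as a reduced scheme.
Hence $\Psi$ is a combination of the functions $q^{2(w\rho,p)}$.

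For $p_0\in P_0$, multiplicativity shows that $k(p_0,\lambda)$ does not depend on
$\lambda$. Suppose that $J_m^{\beta,\gamma}\neq0$. Since $\G$ is a tensor
automorphism, $k(\beta-\gamma,\cdot)=1$, so $\beta-\gamma$ is a period of $\Psi$.
Therefore $(w\rho,\beta-\gamma)=0$ whenever $c_w\neq0$.

Fix such a $w$. Then $\nu\mapsto(w\rho,\nu)$ is a grading of $\cF$. The projections
on its top components $\eta_\lambda(V_\mu[w\mu])$ form a new line system, which
commutes with $\G$. It replaces $\Psi(p)$ by $\Psi(wp)$, so that now $c_1\neq0$.
The preceding argument then shows that the new $J$ is graded.
\end{proof}

\begin{prop}\label{indep}
With the choice of proposition~\ref{chamber}, the $\iota_i(m)$ are linearly
independent for every $m$.
\end{prop}

\begin{proof}
We identify $\cF(V)$ with $V$ at each height by means of $\eta$. Since
$b(\kappa,\kappa)\neq1$ for $\kappa\neq0$, we have:
\begin{itemize}
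\item[$(**)$] a $\Lambda$-graded subspace of $V$ which is stable under the
$g_\kappa$, $\kappa\in P_0$, is $P$-graded.
\end{itemize}

{\it Step 1: neutral vectors.} Call $x$ {\em neutral at $m$} if
$J_m(x\otimes y)=x\otimes y$ for all $y$. Such vectors form a $\Lambda$-graded
subspace. Call the elements $(1\otimes\phi)J_m^{\beta,\gamma}\in U^+_\beta$ the
{\em legs} of $J_m$. If $x$ is neutral at $m+\nu$ and $y$ has weight $\nu$, then
(\ref{middle}) gives
\begin{equation}\label{neutral}
(\Delta\otimes\id)(J_m)(x\otimes y\otimes z)=x\otimes J_m(y\otimes z).
\end{equation}
The component in which the middle factor keeps the weight $\nu$ says that
$g_\nu^{-1}x$ is neutral at $m$. By $(**)$, the neutral vectors form a $P$-graded
subspace, which does not depend on $m$. By (\ref{neutral}), tensor products of
neutral vectors are neutral, and $u(x\otimes y)=x\otimes uy$ for every leg $u$ and
every neutral $x$.

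Suppose that the $\iota_i(m)$ are dependent for some $m$. Then a nonzero
combination of the vectors $f_iv_\rho$ is neutral, hence so is one of them, and the
corresponding $\iota_i$ vanishes identically. It follows that $f_iv_{\varpi_i}$ is
neutral, and by taking tensor products that all the $v_{s_i\mu}$ are neutral.

Let $w$ be of maximal length such that $v_{w\mu}$ is neutral for all $\mu\in P^+$.
We have just seen that $w\neq1$. Fix $i$ with $w\alpha_i<0$, and put
$V=V_{\varpi_i}$ and $x=v_{w\varpi_i}$. We shall show that the braiding preserves
the line $\C x$, and then obtain a contradiction from (\ref{traces}).

\smallskip
{\it Step 2: a stable subspace.} The inverse braiding is carried by $\cF$ to
$\sigma(\lambda)=J(\lambda)^{-1}c^{-1}J(\lambda):V\otimes W\to W\otimes V$. Let
$X(\lambda)\subset V$ be spanned by the vectors
$(\xi\otimes1)\sigma(\lambda)(x\otimes y)$, for all $W$, $y\in W$ and
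$\xi\in W^*$. This subspace is $\Lambda$-graded and contains $x$. It lies in
$U^-x$, because $x$ is neutral. The hexagon identity gives
\begin{equation}\label{stable}
\sigma(\lambda)\big(X(\lambda+\nu)\otimes W[\nu]\big)\subset W\otimes X(\lambda).
\end{equation}
For $y\in\bar V_\kappa[\nu]$, triangularity gives
$(\bar v_\kappa^*\otimes1)\sigma(\lambda)(v\otimes y)=
g_\kappa B_{\lambda+\nu}(\phi_y)v$, in the notation of the proof of
proposition~\ref{linear}. Taking $y=\bar v_\kappa$, we get
$g_\kappa X(m)\subset X(m+\kappa)$ for dominant $\kappa$.

Choose $m_0$ with $\dim X(m_0)$ maximal, and call the heights in $m_0+P^+$
{\em high}. Then $X(m_0+\kappa)=g_\kappa X(m_0)$ for dominant $\kappa$. By $(**)$,
$X=X(m_0)$ is $P$-graded. It equals $X(m)$ for all high $m$, and contains $X(m)$
for all $m$. Taking general $y$, we see that the legs of $J_m$ preserve $X$ when
$m$ is high.

Given $W$, choose $\lambda$ such that $\lambda$ and its translates by the weights
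of $W$ are high. Then (\ref{stable}) gives $\sigma(\lambda)(X\otimes W)=W\otimes X$
by a dimension count. Hence $cJ(\lambda)(W\otimes X)\subset X\otimes W$, and so
\begin{equation}\label{Rstable}
R(y\otimes X)\subset W\otimes X\qquad\mbox{for every neutral }y\in W.
\end{equation}

{\it Step 3: $X=\C x$.} Let $A$ be the span of the homogeneous natural
endomorphisms $u$ such that $u(v_{w\mu}\otimes y)=v_{w\mu}\otimes uy$ for all $\mu$
and $y$. Apply proposition~\ref{gauge} to the forgetful functor, with one height
and the lines $\C v_{w\mu}$. The resulting natural isomorphism sends weight $\nu$
to weight $w\nu$, as one sees by letting the torus act. By
proposition~\ref{natural}, it conjugates the algebra $U^+$ of some presentation
onto $A$. So the weights of $A$ lie in $wQ^+$, and its component of weight
$w\alpha_k$ is spanned by the conjugate $e_k^w$ of the generator $e_k$. By step 1,
all legs belong to $A$.

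We claim that each $e_k^w$ preserves $X$. Put $y=v_{w\varpi_k}$ and
$y'=v_{ws_k\varpi_k}$.

Suppose that $w\alpha_k>0$. By the maximality of $w$, the vector $y'$ is not
neutral. So for high $m$, some leg $u$ of $J_m$ with nonzero weight has $uy'\neq0$.
Since $u\in A$, its weight must be $w\alpha_k$. Thus $u$ is a nonzero multiple of
$e_k^w$, and it preserves $X$.

Suppose that $w\alpha_k<0$. Let $y'^*$ be the weight covector dual to $y'$, and put
$uz=(y'^*\otimes1)R(y\otimes g_{w\varpi_k}^{-1}z)$. This operator has weight
$w\alpha_k$, and it preserves $X$ by (\ref{Rstable}). It lies in $A$, because
$(\id\otimes\Delta)R=R_{13}R_{12}$ and $\hR$ fixes $y\otimes v_{w\mu}$. To see that
$u\neq0$, consider the two dimensional weight space spanned by $y\otimes y'$ and
$y'\otimes y$. The operator $\hR$ fixes $y'\otimes y$. If $uy'=0$, it also fixes
$y\otimes y'$, and $c^2$ is scalar on this space. But the eigenvalues of $c^2$ on
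$V_{2\varpi_k}$ and $V_{2\varpi_k-\alpha_k}$ differ by the factor
$q^{2(\alpha_k,\alpha_k)}\neq1$. This proves the claim.

Any weight vector of $V$ outside $\C x$ can be carried by the $e_k^w$ to a nonzero
multiple of $v_{ws_i\varpi_i}$. This vector has weight $w\varpi_i-w\alpha_i$, which
is higher than that of $x$, so it is not in $U^-x$. Therefore $X=\C x$.

\smallskip
{\it Step 4: the trace.} We now know that
$\sigma(\lambda)(x\otimes V)\subset V\otimes x$ for all $\lambda$. Evaluate the
second identity (\ref{traces}) on $x$. Only the vector $x\otimes x$ contributes,
and $\sigma(\lambda)$ multiplies it by $q^{-(\varpi_i,\varpi_i)}$. So $\G$ acts on
$x$ by $q^{-2(\rho,\varpi_i)}$ at every height. This means that
\[
\Psi(p+w\varpi_i)=q^{2(\rho,\varpi_i)}\Psi(p)\qquad(p\in P).
\]
As $c_1\neq0$, we get $(\rho,w\varpi_i)=(\rho,\varpi_i)$, hence
$w\varpi_i=\varpi_i$. This is impossible, since $w\alpha_i<0$.
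\end{proof}

\begin{proof}[Proof of the theorem]
The first assertion is proposition~\ref{exist}. For the converse,
propositions~\ref{lines}, \ref{gauge} and~\ref{chamber} identify $\cF$ with a
graded triangular solution. By propositions~\ref{indep} and~\ref{linear}, this
solution comes from a non-resonant datum.
\end{proof}

For finite height sets we can also say exactly when two solutions are isomorphic.

\begin{prop}\label{finite}
The isomorphism classes of connected twists of subexponential growth with finitely
many heights are in bijection with the triples $(P_0,T,b_0)$, where
\begin{enumerate}
\item $P_0$ is a subgroup of finite index in $P$;
\item $T$ is a Belavin--Drinfeld triple without cycles, and
$\alpha_i-\alpha_{Ti}\in P_0$ whenever $Ti$ is defined;
\item $b_0$ is a bicharacter of $P_0$ with $b_0(\kappa,\kappa)=q^{(\kappa,\kappa)}$
and $b_0(\kappa,\alpha_i-\alpha_{Ti})=q^{-2(\kappa,\alpha_{Ti})}$ for
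$\kappa\in P_0$.
\end{enumerate}
The number of heights is the index of $P_0$.
\end{prop}

\begin{proof}
For $\kappa\in P_0$, condition (\ref{datum}) is the last equation in 3, with $b_0$
the restriction of $b$. If $T$ had a cycle, with $\beta$ the sum of its roots, the
product of these equations would give $q^{2(\kappa,\beta)}=1$ on $P_0$. This is
impossible for a subgroup of finite index. So a datum gives a triple. Conversely,
any triple comes from a datum: extend $b_0$ to $P$, and choose nonzero values
$t_{Ti,i}(0)$. This datum is non-resonant, and conjugation by the torus changes the
$t_{Ti,i}(0)$ arbitrarily.

In the solution attached to a datum, the lines $\C v_\mu$ form a line system, and
the corresponding $\eta$ is the identity. We claim that $\G$ acts on these lines by
$q^{-2(\rho,\mu)}$. The eigenvalue is unchanged under conjugation by the torus. It
depends continuously on $t$, since $\G$ is expressed through matrix elements of
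$J^{\pm1}$ and the duality maps. So we may assume $t=0$. Then $J=\hR^{-1}$, the
braiding $\sigma$ sends $v_\mu\otimes W$ to $W\otimes v_\mu$, and the claim follows
as in step 4 above.

Hence $\G=q^{-2\rho}$, and the lines are eigenspaces of $\G$. They are therefore
preserved by any isomorphism of twists. They determine $P_0$, and their class in
$H^2(P_0,\C^\times)$ determines $b_0$. Rescaling their generators changes $b$ among
the extensions of $b_0$, and multiplies $\eta_\lambda$ by a scalar on each weight
space. This does not affect which entries of $(1-t)^{-1}$ vanish, by
(\ref{iota}), so $T$ is determined too.

Conversely, let two data have the same triple. Such a rescaling gives them the same
$b$. The rescaled solution is still graded and triangular, and its $\iota_i(m)$ are
still independent, so it comes from a datum with the same $T$. A conjugation by the
torus then makes the two functions $t$ equal.
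\end{proof}

\medskip
{\it Example: McKay graphs}
\medskip

Let $H$ be a finite subgroup of the simply connected group of $\fG$. Suppose that a
twist on the set of irreducible representations of $H$ has the multiplicities
$\dim\Hom_H(\lambda',V\otimes\lambda)$. It is connected, finite and of polynomial
growth. By the theorem, exactly $\dim V$ edges of $V$ leave every height. The
positive eigenvector $\lambda\mapsto\dim\lambda$ is then constant, so $H$ is
abelian. For $sl(2)$, proposition~\ref{finite} gives exactly one twist for each
cycle graph and none for the affine diagrams of types $D$ and $E$, in agreement
with \cite{EO}.

\section{Conclusion}

On a homogeneous height graph of subexponential growth, the linear equation of
\cite{ABRR}, in the modified form (\ref{lineq}), accounts for every solution of the
shifted cocycle equation. Several questions are not settled here.

The first concerns graphs with a boundary, such as those of non-abelian Levi
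subgroups \cite{Ho} or of quantum symmetric pairs. They are not homogeneous, and
section~\ref{sec:lines} does not apply to them. A classification under the growth
condition alone would have to describe how the solutions behave near the walls.

The second concerns resonance. When $T$ has cycles, our condition is the
non-degeneracy of the explicit forms $S$ of proposition~\ref{exist}. A product
formula for their determinants, for an arbitrary $T$, would make the list fully
explicit.

Finally, our argument uses the semisimplicity of $\cC$ and the positivity of the
scalar product on weights. It does not cover roots of unity, nor the Lie
superalgebras which are also treated in \cite{ABRR}.

\end{document}
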